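\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\zb}{\bar z}
\newcommand{\p}{\partial}
\newcommand{\ind}{\mathsf i}
\newcommand{\rind}{\mathsf j}
\newcommand{\sgn}{\operatorname{\mathsf{sign}}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\LL}{\mathcal L}
\newcommand{\TT}{\mathcal T}
\newcommand{\JJ}{\mathcal J}
\newcommand{\OO}{\mathcal O}

\begin{document}

\title{\bf Loewner's index conjecture and singular points of analytic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Loewner conjectured that if $f$ is a real function on the plane, an
isolated zero of the vector field $\p_{\zb}^n f$ has index at most $n$.
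We prove this for analytic $f$ and every $n$, and extend the bound to
variable coefficients and nonisolated zeroes. Let $L$ be a linear
differential operator with analytic coefficients whose principal part
at the origin is $\p_{\zb}^n$.

\smallskip\noindent
{\bf Theorem.} If $f$ is real analytic and vanishes at the origin to
order at least $2n-1$, and $Lf\not\equiv0$, then the line field spanned
by $Lf$ has index at most $n$ there.

\smallskip\noindent
This settles the analytic case of the conjectures of Loewner and
Carath\'eodory type for inflection points of convex surfaces in $\RR^4$,
for affine umbilics, and for quadratic points of convex projective
surfaces. For $C^\infty$ functions the bound fails, even when their
Taylor series is nontrivial.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

We work near the origin of the plane, with coordinate
$z=x+iy=re^{i\theta}$, and regard complex valued functions as vector
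fields. ``Analytic'' always means real analytic. The {\em order} of a
function is the lowest degree occurring in its Taylor series at $0$. The
function is {\em flat} if that series vanishes.

When a vector field $X$ has no zero in a punctured neighborhood of $0$,
its {\em index} $\ind(X)$ is its winding number along a small
counterclockwise circle about $0$.

Following {\sc M. Hirsch} \cite{Hirsch}, a line field {\em controls} a
vector field if it contains it at every point. Hirsch constructs such
line fields across curves of zeroes by dividing out the leading power of
a defining function. For an analytic germ $Y\not\equiv0$ this division
gives
\begin{equation}\label{eq:factor}
Y=hX,
\end{equation}
where $h$ is a greatest common divisor of $\re Y$ and $\im Y$ in
$\RR\{x,y\}$. The components of $X$ are coprime, so $X$ vanishes at most
at $0$. It spans the unique line field controlling $Y$ in a punctured
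neighborhood of $0$. We call $\rind(Y):=\ind(X)$ the {\em reduced index}
of $Y$. If $0$ is an isolated zero of $Y$, then $h$ has constant sign
off $0$ and $\rind(Y)=\ind(Y)$.

A {\em Loewner operator} of order $n\ge1$ is an operator
\[
L=\sum_{a+b\le n}c_{ab}\,\p_z^a\p_{\zb}^b
\]
with complex valued analytic coefficients, such that $c_{0n}(0)=1$ and
$c_{ab}(0)=0$ for all other pairs with $a+b=n$. The terms of lower order
are arbitrary.

\subsection{Statement of the main results}\label{sec:main}

The first result is Loewner's conjecture for analytic functions.

\begin{theorem}\label{th:loewner}
Let $f$ be a real valued analytic germ with $\p_{\zb}^nf\not\equiv0$.
Then $\rind(\p_{\zb}^nf)\le n$. In particular, an isolated zero of
$\p_{\zb}^nf$ has index at most $n$.
\end{theorem}

\noindent
Equality holds for $f=|z|^{2n}$.

For isolated zeroes and $n=2$ this is the theorem of {\sc H. Hamburger}
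\cite{Hamburger}, which implies Carath\'eodory's conjecture that an
analytic ovaloid has at least two umbilics. Its long proof has been
reworked several times \cite{Bol,Klotz,Scherbel,Ivanov}. For homogeneous
$f$ and arbitrary $n$ the bound comes from a theorem of {\sc C. Loewner}
\cite{Loewner} on periodic functions. {\sc C. Titus} \cite{Titus}
published a proof for isolated zeroes and all $n$. Its completeness has
been disputed (see \cite{Scherbel}), and we know of no other proof for
$n\ge3$.

The main theorem allows variable coefficients, which the applications
need. To our knowledge it is new even for $n=2$.

\begin{theorem}\label{th:main}
Assume:
\begin{description}
\item[(a)] $L$ is a Loewner operator of order $n$,
\item[(b)] $f$ is a real valued analytic germ of order at least $2n-1$,
\item[(c)] $Lf\not\equiv0$.
\end{description}
Then $\rind(Lf)\le n$.
\end{theorem}

\noindent
The number $2n-1$ cannot be lowered. If $f=|z|^{2n-2}$ and
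$L=\p_{\zb}^n+z^N$, then $Lf=z^Nf$ has index $N$.

The proof occupies Section \ref{sec:proof}. To each arc leaving the
origin we attach $n+1$ power series. As the arc moves, they obey a
tridiagonal system whose off-diagonal coefficients are sign preserving
operators. Dividing out leading powers, as Hirsch does, shows that their
signs behave like those of a Sturm sequence. The use of three-term
recurrences in this problem goes back to Loewner and Titus. Counting
sign changes in tridiagonal systems is also a known method; see
{\sc J. Smillie} \cite{Smillie}. The new point is that the recurrence
holds exactly, on the space of arcs. This makes it unnecessary to
resolve the singularity.

Passing to Taylor polynomials extends Theorems \ref{th:loewner} and
\ref{th:main} to $C^\infty$ data satisfying $|Lf|\ge c|z|^M$ for some
$c,M>0$; compare \cite{GMS}. In Hirsch's theorem on common zeroes it is
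enough to assume nonflatness. Here it is not.

\begin{theorem}\label{th:smooth}
For every even $N\ge4$ there is a real valued $C^\infty$ germ $f$ such
that:
\begin{description}
\item[(i)] the Taylor series of $f$ is a positive multiple of $y^{2N+2}$,
\item[(ii)] $0$ is an isolated zero of $\p_{\zb}^2f$, of index $N$.
\end{description}
\end{theorem}

\noindent
This is proved in Section \ref{sec:index}.\footnote{We recall an
announcement in 2026 of $C^\infty$ counterexamples to the conjectures of
Loewner and Carath\'eodory, flat at the singular point and built from a
periodic function without umbilics. We have not been able to consult it.
We claim no priority for the failure of the smooth conjecture, or for
the use of a periodic model.}

\subsection{Applications}\label{sec:apps}

A surface in $\RR^4$ has at each point a linear family of second
fundamental forms, one for each normal vector. It is {\em locally
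strictly convex} if this family always contains a definite form. An {\em
inflection point} is then a point where the family has dimension one. At
any other point, the kernels of the nonzero degenerate members of the
family are two lines, the {\em asymptotic directions}.

{\sc R. Garcia, D. Mochida, M. Romero Fuster \& M. Ruas} \cite{GMRR}
proved that a generic locally convex sphere has inflection points. The
analogues of the conjectures of Loewner and Carath\'eodory ask for the
two conclusions below, without genericity. {\sc C. Gutierrez \& M. Ruas}
\cite{GR} obtained the index bound under nondegeneracy assumptions on
Newton polygons.

\begin{theorem}\label{th:R4}
Let $M$ be an analytic, locally strictly convex surface immersed in
$\RR^4$. Then:
\begin{description}
\item[(i)] the asymptotic line fields have index at most $1$ at each
isolated inflection point,
\item[(ii)] if $M$ is a sphere, it has at least two inflection points.
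\end{description}
\end{theorem}

\begin{proof}
In suitable linear coordinates $M$ is locally a graph $(x,y,u,v)$ with
$D^2v$ positive definite. Its second fundamental forms are the linear
combinations of $D^2u$ and $D^2v$. Thus (i) is Proposition
\ref{th:hessian} below.

If a sphere had at most one inflection point, the remaining points would
form a simply connected set, on which we could select an asymptotic line
field. The indices of that field must add up to $2$ by the
Poincar\'e-Hopf theorem, contradicting (i).
\end{proof}

Part (i) is false for $C^\infty$ surfaces, as the graph
$(x,y,f,x^2+y^2)$ with $f$ from Theorem \ref{th:smooth} shows.

A transversal field $\xi$ along a surface in $\RR^3$ is {\em equiaffine}
if $d\xi$ takes values in the tangent planes. The eigenlines of $d\xi$
are its {\em principal directions}, and the points where $d\xi$ is
scalar are its {\em umbilics}. Examples are the Euclidean normal,
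Blaschke's affine normal, and the normal defined by a norm whose unit
sphere is smooth and positively curved.

\begin{corollary}\label{th:affine}
Let $M\subset\RR^3$ be an analytic surface of positive curvature and
$\xi$ an analytic equiaffine field. Every isolated umbilic of $\xi$ has
index at most $1$. In particular, an analytic ovaloid has at least two
affine umbilics.
\end{corollary}

\begin{proof}
Write $M$ locally as the graph of a function $\phi$ with positive
definite Hessian, and use $p=\nabla\phi$ as coordinates. The horizontal
position is then $\nabla v(p)$, where $v$ is the Legendre transform of
$\phi$. Write $\xi=(\xi',\xi_3)\in\RR^2\times\RR$. Tangency of $d\xi$
means $d\xi_3=p\cdot d\xi'$, so $\xi'=\nabla u$ for
$u:=p\cdot\xi'-\xi_3$. Hence $d\xi$ is represented by
$(D^2v)^{-1}D^2u$, and the proof of Theorem \ref{th:R4} applies.
\end{proof}

Hamburger's bound for Euclidean umbilics, with no curvature assumption,
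also follows from Theorem \ref{th:R4}. Indeed, lift $M$ by
$p\mapsto(p,|p|^2)$. The second fundamental forms of the lift are
spanned by the two fundamental forms of $M$.

Now let $M$ be a locally strictly convex surface in projective
$3$-space, given in an affine chart as the graph of $u$. Its {\em
Darboux directions} are the three lines on which the trace-free part of
$D^3u$, relative to $D^2u$, vanishes. They are classical projective
invariants. They are undefined at the {\em quadratic points}, where this
cubic form is zero. {\sc M. Craizer \& R. Garcia} \cite{CG} formulated
conjectures of Loewner and Carath\'eodory type for quadratic points, and
proved the index bound in the semi-homogeneous case.

\begin{theorem}\label{th:quadratic}
Let $M$ be an analytic, locally strictly convex surface in projective
$3$-space. Then:
\begin{description}
\item[(i)] the Darboux directions have index at most $1$ at each
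isolated quadratic point,
\item[(ii)] if $M$ is a sphere, it has at least two quadratic points.
\end{description}
\end{theorem}

\begin{proof}
Place the quadratic point at $0$, with $u=|z|^2+O(r^3)$. The form $D^2u$
has a complex null vector $e=\p_{\zb}+\mu\p_z$, where $\mu$ is an
analytic function of $D^2u$ and $\mu(0)=0$. Put $C(u):=D^3u(e,e,e)$. If
$\omega,\bar\omega$ is the basis dual to $\bar e,e$, the trace-free part
of $D^3u$ is $2\re(C(u)\,\bar\omega^3)$. So the Darboux directions have
index $\frac13\ind(C(u))$.

Since $C(u)(0)=0$, the cubic part of $u$ is $(az+\bar a\zb)|z|^2$ for
some $a\in\CC$. Define the graph $q$ of a quadric through $0$ by
\[
q=|z|^2+(az+\bar a\zb)q+bq^2 .
\]
Then $f:=u-q$ has order at least $4$, and we choose $b\in\RR$ so that
$f$ has no term in $|z|^4$. Differentiating the equation of the quadric
three times shows that $D^2q$ divides $D^3q$. Thus $C(q)=0$, and
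\[
C(u)=Lf,\qquad\text{where}\quad
L\psi:=\int_0^1\frac{d}{d\epsilon}\Big|_{\epsilon=0}
C(q+sf+\epsilon\psi)\,ds .
\]
Here $L$ is a Loewner operator of order $3$.

If $f$ has order $4$, then $Lf$ has order $1$ and Proposition
\ref{th:order} gives $\ind(Lf)\le1$. Otherwise Theorem \ref{th:main}
gives $\ind(Lf)\le3$. This proves (i), and (ii) follows as in Theorem
\ref{th:R4}.
\end{proof}

For other results on indices of umbilics see \cite{AFU,GMS,SX}.

\section{Index calculations}\label{sec:index}

We shall use the following fact repeatedly. If a loop in
$\CC\setminus\{0\}$ crosses a line through $0$, and counterclockwise
crossings are counted positively, then the net number of crossings is
twice its winding number.

\begin{proposition}\label{th:order}
If an analytic germ $Y$ has finite order $k$, then $|\rind(Y)|\le k$.
\end{proposition}

\begin{proof}
One component of the field $X$ in (\ref{eq:factor}) has order at most
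$k$. By the Weierstrass preparation theorem, the zero set of that
component has at most $2k$ half-branches at $0$. So along a small
circle, $X$ meets one of the axes at most $2k$ times.
\end{proof}

The next two arguments rest on Theorem \ref{th:main}, whose proof does
not use them.

\begin{proof}[Proof of Theorem \ref{th:loewner}]
By Proposition \ref{th:order} we may assume that $\p_{\zb}^nf$ has order
greater than $n$. Then each monomial $z^a\zb^b$ of $f$ with $b\ge n$ has
degree greater than $2n$. Since $f$ is real, so does each monomial with
$a\ge n$. The remaining monomials form a real polynomial annihilated by
$\p_{\zb}^n$. Subtract it and apply Theorem \ref{th:main}.
\end{proof}

\begin{proposition}\label{th:hessian}
Let $u,v$ be real valued analytic germs with $D^2v$ positive definite.
Assume $D^2u$ is a multiple of $D^2v$ at $0$ and at no other point. Then
the eigenlines of $D^2u$ relative to $D^2v$ have index at most $1$.
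\end{proposition}

\begin{proof}
After a linear change of coordinates, $v_{\zb\zb}(0)=0$. Subtract from
$u$ a multiple of $v$ and an affine function, to obtain $f$ of order at
least $3$. Put
\[
Lf:=f_{\zb\zb}-\frac{v_{\zb\zb}}{v_{z\zb}}\,f_{z\zb},\qquad
H:=D^2f-\frac{f_{z\zb}}{v_{z\zb}}\,D^2v .
\]
Then $L$ is a Loewner operator of order $2$, and the value of $H$ on the
vector $e^{i\phi}$ is $2\re(e^{-2i\phi}Lf)$. Off the origin $H$ is
therefore indefinite. Relative to $D^2v$ it has the same eigenlines as
$D^2u$. One of them lies in the cone $H>0$, whose axis has angle
$\frac12\arg Lf$. The other is transverse to it. Both have index
$\frac12\ind(Lf)$, which is at most $1$ by Theorem \ref{th:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:smooth}]
Put $d:=2N+2$. Let $Q(\eta)$ be twice the Chebyshev polynomial of degree
$N$. For each real $\tau$, the equation $Q(\eta)=\cos\tau$ has $N$
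simple real roots. Choose a polynomial $Q_2$ with $Q_2''=Q$, and for
$\delta>0$ set
\[
P(\tau,\eta):=Q_2+\delta\left(\eta^d+Q^2\sin\tau
-\tfrac12Q\sin2\tau\right).
\]
The terms other than $\delta\eta^d$ have degree at most $d-2$ in $\eta$.
Hence there is $R$, independent of $\delta$, with
\[
P_{\eta\eta}-\cos\tau\ge\delta\eta^{d-2}\qquad(|\eta|\ge R).
\]
Moreover
\[
P_{\tau\eta}=\delta Q'\,(2Q\cos\tau-\cos2\tau),
\]
and the last factor equals $1$ where $Q=\cos\tau$. By periodicity in
$\tau$, we can therefore fix $\delta$ so small that:
\begin{itemize}
\item[$(*)$] For every $\tau$, the function $P_{\eta\eta}-\cos\tau$ has
exactly $N$ real zeroes. They lie in $(-R,R)$, and
$P_{\eta\eta\eta}P_{\tau\eta}>0$ at each of them.
\end{itemize}

For $x\ne0$ put $\kappa:=e^{-1/|x|}$, $\tau:=-x^{-2}$ and
$\eta:=y/\kappa$. Let $F(x)$ be the flat $C^\infty$ function with
$F''=\kappa^{d-2}\cos\tau$, and define
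\[
f(x,y):=\kappa^dP(\tau,\eta)+F(x).
\]
The first summand is $\delta y^d+\sum_{j\le d-2}\kappa^{d-j}p_j(\tau)y^j$,
where the $p_j$ are trigonometric polynomials. Thus $f$ extends smoothly
across $x=0$ and satisfies (i).

As $x\to0$,
\begin{align*}
f_{yy}-f_{xx}&=\kappa^{d-2}\Big(P_{\eta\eta}-\cos\tau
 +\sum_{j\le d-2}O(x^{-6}\kappa^2)\,\eta^j\Big),\\
f_{xy}&=2x^{-3}\kappa^{d-1}\big(P_{\tau\eta}+O(|x|)\big)
 \qquad(|\eta|\le R),
\end{align*}
where the error coefficients in the first line depend only on $x$. By
$(*)$, for each small $x\ne0$ the function $A:=f_{yy}-f_{xx}$ has
exactly $N$ zeroes in $y$. They satisfy $|y|<R\kappa$ and
$xA_yf_{xy}>0$. On the line $x=0$ we have $A=\delta d(d-1)y^{d-2}$.

Consequently $4\p_{\zb}^2f=-A+2if_{xy}$ has an isolated zero at $0$.
Traverse the boundary of a small square centered at $0$ counterclockwise.
The field crosses the imaginary axis $N$ times on each vertical side,
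and nowhere else. All these crossings are counterclockwise, because
$xA_yf_{xy}>0$. The index is $N$.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

Put $\rho:=r\p_r$ and $\LL:=(-2i\zb)^nL$. Since
$2\zb\p_{\zb}=\rho+i\p_\theta$,
\begin{equation}\label{eq:polar}
\LL=\prod_{j=0}^{n-1}\big(\p_\theta-i(\rho-2j)\big)+r\LL_1 .
\end{equation}
Here $\LL_1$ is a polynomial of degree at most $n$ in $\rho$ and
$\p_\theta$. Its coefficients are analytic in $(r,\theta)$ near $r=0$,
and $2\pi$-periodic in $\theta$.

For real $\lambda>2n-2$, define monic real polynomials $p_n,p_{n-1}$ by
\begin{equation}\label{eq:hb}
\prod_{j=0}^{n-1}\big(\zeta-i(\lambda-2j)\big)
=p_n(\zeta)-i\sigma p_{n-1}(\zeta),\qquad
\sigma:=\sum_{j=0}^{n-1}(\lambda-2j)>0 .
\end{equation}

\begin{lemma}\label{th:euclid}
Let $0\le m\le n-1$.
\begin{description}
\item[(i)] The $2m+2$ polynomials $\zeta^jp_n$, $\sigma\zeta^jp_{n-1}$
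$(0\le j\le m)$ have an invertible matrix of coefficients in the degrees
$n-1-m,\dots,n+m$.
\item[(ii)] In the unique linear combination of them that is monic of
degree $n-1-m$, the coefficient of $\sigma\zeta^mp_{n-1}$ is positive.
\end{description}
\end{lemma}

\begin{proof}
The roots of the product in (\ref{eq:hb}) lie in the open upper half
plane. By the Hermite-Biehler theorem \cite[\S6.3]{RS}, its real and
imaginary parts have real, simple, strictly interlacing roots. Euclid's
algorithm preserves interlacing, and gives monic polynomials $p_k$ of
degree $k$ with
\[
\beta_kp_{k-1}=(\zeta-a_k)p_k-p_{k+1},\qquad\beta_k>0
\qquad(1\le k\le n-1).
\]
By induction $p_{n-1-m}=U_mp_n+V_m\sigma p_{n-1}$, where $U_m,V_m$ have
degree at most $m$ and the coefficient of $\zeta^m$ in $V_m$ is
$(\sigma\beta_{n-1}\cdots\beta_{n-m})^{-1}$. The span of the given
polynomials thus contains one polynomial of each degree from $n-1-m$ to
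$n+m$. Both assertions follow.
\end{proof}

\paragraph{Arcs and pencils.}
Fix a positive integer $q$, to be chosen later. Real series in $r^{1/q}$
are ordered by the sign of their leading coefficient. An {\em arc} is a
series $\gamma\in\RR[[r^{1/q}]]$, thought of as the curve
$\theta=\gamma(r)$. Two arcs $\gamma_0<\gamma_1$ span the {\em pencil}
\[
\gamma_t:=\gamma_0+tw,\qquad w:=\gamma_1-\gamma_0>0,\qquad0\le t\le1 .
\]

Let $\Lambda:=\{\lambda\in\frac1q\mathbb Z:\lambda\ge2n-1\}$, and let
$\OO$ be the ring of real valued analytic functions of $t\in[0,1]$.
Consider formal series $\sum_{\lambda\in\Lambda}\psi_\lambda r^\lambda$.
Let $V$ be the space of those with coefficients in $\OO$. Let $W$ be the
space of those whose coefficients are real valued analytic functions of
$\theta\in\RR$. Hypothesis (b) says that $f\in W$.

For $\psi\in W$, Taylor expansion at $\theta=\gamma_t(0)$ defines
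$\psi^*:=\psi(r,\gamma_t(r))\in V$. We use the same notation for other
series in $r^{1/q}$. The chain rule gives
\begin{equation}\label{eq:chain}
(\rho\psi)^*=\rho(\psi^*)-(\rho\gamma_t)(\p_\theta\psi)^*,\qquad
\p_t(\psi^*)=w\,(\p_\theta\psi)^* .
\end{equation}
Notice that $\rho\gamma_t$ has no constant term.

\paragraph{Triangular operators.}
Let $\TT$ be the ring of $\OO$-linear operators on $V$ given by
triangular matrices:
\[
a(r^\lambda)=\sum_{\mu\ge\lambda}a_{\mu\lambda}r^\mu,\qquad
a_{\mu\lambda}\in\OO .
\]
It contains $\rho$ and multiplication by any element of
$\OO[[r^{1/q}]]$. It is closed under differentiating the entries in $t$.

The {\em symbol} of $a$ at $\lambda$ is $a_{\lambda\lambda}$. For each
$\lambda$ this is a ring homomorphism $\TT\to\OO$. A square matrix over
$\TT$ is invertible if all its symbols are, since the inverse can then
be computed recursively.

Call $a$ {\em positive} if all its symbols are positive constants. A
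positive operator has a positive inverse, and multiplies the leading
term of any series by a positive constant.

A {\em form} is a map $W\to V$ that is a finite sum
\[
\sum_ka_k\Phi_k,\qquad a_k\in\TT,\qquad\Phi_k\psi:=(\p_\theta^k\psi)^* .
\]
The coefficients $a_k$ are unique: for fixed $t$, they are recovered by
applying the form to the series $r^\lambda(\theta-\gamma_t(r))^k$. The
{\em degree} of a form is the largest $k$ with $a_k\ne0$, and the form
is {\em monic} if this coefficient is $1$. Its symbol at $\lambda$ is
the polynomial $\sum_k(a_k)_{\lambda\lambda}\zeta^k$. Forms make up a
left $\TT$-module, closed under $\p_t$, and $\p_t\Phi_k=w\Phi_{k+1}$.

By (\ref{eq:polar}) and (\ref{eq:chain}), the map
$\psi\mapsto(\p_\theta^j\LL\psi)^*$ is a complex form of degree $n+j$,
whose symbol is $\zeta^j$ times the polynomial (\ref{eq:hb}). For $j=0$
its top coefficient is multiplication by a complex series $\epsilon$
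with constant term $1$. Define real forms $A_j,B_j$ by
\begin{equation}\label{eq:AB}
A_j\psi-iB_j\psi:=\epsilon^{-1}(\p_\theta^j\LL\psi)^* .
\end{equation}
Their symbols are $\zeta^jp_n$ and $\sigma\zeta^jp_{n-1}$. The form
$A_0$ is monic of degree $n$, and $B_0$ has degree $n-1$.

Let $\JJ_m$ be the module generated by $A_0,B_0,\dots,A_m,B_m$.
Differentiating (\ref{eq:AB}) gives
\begin{equation}\label{eq:shift}
\p_tA_j\equiv wA_{j+1},\qquad\p_tB_j\equiv wB_{j+1}\pmod{\JJ_j}.
\end{equation}
In particular $\p_t\JJ_m\subset\JJ_{m+1}$.

\begin{lemma}\label{th:tri}
To each pencil one can attach monic forms $F_k$ of degree $k$,
$0\le k\le n$, with the following properties:
\begin{description}
\item[(i)] $F_n=A_0$ and $F_{n-1}=v_0B_0$, with $v_0$ positive.
\item[(ii)] The value of $F_k$ at $t$ depends only on the arc $\gamma_t$
modulo $2\pi$, and not on the pencil.
\item[(iii)] Put $F_{-1}=0$. For $0\le k\le n-1$,
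\begin{equation}\label{eq:tri}
\p_tF_k=wF_{k+1}+\alpha_kF_k+b_kF_{k-1},
\end{equation}
where $\alpha_k\in\TT$ and $b_k$ is a composition $v\,w\,v'$ with $v,v'$
positive.
\end{description}
\end{lemma}

\begin{proof}
Let $0\le m\le n-1$. Consider the coefficients of the generators of
$\JJ_m$ at $\Phi_{n-1-m},\dots,\Phi_{n+m}$. They form a square matrix
over $\TT$, which is invertible by Lemma \ref{th:euclid}(i). Therefore:
\begin{itemize}
\item the generators are a basis of $\JJ_m$,
\item $\JJ_m$ contains no nonzero form of degree less than $n-1-m$,
\item $\JJ_m$ contains a unique monic form of degree $n-1-m$.
\end{itemize}
Call this last form $F_{n-1-m}$, and let $v_m$ be its coefficient at the
basis element $B_m$. Taking symbols and applying Lemma
\ref{th:euclid}(ii) shows that $v_m$ is positive.

Put $F_n:=A_0$. The form $F_{n-1}$ has no component along $A_0$, by
degree, so (i) holds. The values of $A_j,B_j$ at $t$ depend only on
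$\gamma_t$ modulo $2\pi$, and matrix inversion commutes with evaluation
at $t$. This gives (ii).

The form $\p_tF_k-wF_{k+1}$ has degree at most $k$. For $k=0$ this
already proves (iii). Let $k\ge1$ and $m:=n-1-k$. Choose
$\alpha_k,b_k\in\TT$ so that
\[
\p_tF_k-wF_{k+1}-\alpha_kF_k-b_kF_{k-1}
\]
has no terms of degree $k$ or $k-1$. This form lies in $\JJ_{m+1}$, so
it is zero.

Finally, compare the coefficients of $B_{m+1}$ in (\ref{eq:tri}). On the
left the coefficient is $v_mw$, by (\ref{eq:shift}). On the right it is
$b_kv_{m+1}$, because $F_k,F_{k+1}\in\JJ_m$. Hence
$b_k=v_m\,w\,v_{m+1}^{-1}$.
\end{proof}

\paragraph{Signs along a pencil.}
Put $f_k:=F_kf\in V$, and consider a pencil for which
$(\LL f)^*\ne0$.

Fix $t_0\in[0,1]$. The leading term of a nonzero $S\in V$ factors as
\[
r^e(t-t_0)^m\,u(t),\qquad u(t_0)\ne0 .
\]
Set $\nu(S):=(e,m)$, ordered lexicographically, and $\nu(0):=\infty$.
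For $t\ne t_0$ near $t_0$, the series $S(t)$ has the sign of
$(t-t_0)^mu(t_0)$.

Call $k$ {\em stable} at $t_0$ if $f_k\ne0$ and the second entry of
$\nu(f_k)$ is $0$. In that case $f_k(t)$ has a constant nonzero sign
near $t_0$, including at $t_0$. We use the convention $\sgn0=+1$.

\begin{lemma}\label{th:neighbor}
Suppose $k\le n-1$ is not stable at $t_0$, and fix a side of $t_0$. Then
there is $j=k\pm1$, $j\ge0$, such that $\nu(f_j)<\nu(f_k)$ and
\[
\sgn f_j(t)=\sgn(t-t_0)\,\sgn f_k(t)
\]
for $t$ near $t_0$ on that side.
\end{lemma}

\begin{proof}
By Lemma \ref{th:tri}(iii),
\[
S:=\p_tf_k-\alpha_kf_k=wf_{k+1}+b_kf_{k-1}.
\]
The operators $w$ and $b_k$ are injective, preserve signs, and do not
lower $\nu$.

Suppose $f_k\ne0$, so that $\nu(f_k)=(e,m)$ with $m\ge1$. The
coefficient of $r^e$ in $\alpha_kf_k$ is divisible by $(t-t_0)^m$.
Therefore $\nu(S)=(e,m-1)$, and $S(t)$ has the sign
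$\sgn(t-t_0)\sgn f_k(t)$. If the two summands $wf_{k+1}$ and
$b_kf_{k-1}$ have different $\nu$, choose the one with smaller $\nu$. If
they have equal $\nu$, choose one having the sign of $S$ on the given
side. In both cases the chosen summand has the sign of $S$, and its
$\nu$ is at most $\nu(S)$. This provides $j$.

Suppose $f_k=0$. If one of $f_{k\pm1}$ were zero, both would be. The
recurrence would then give $f_{n-1}=f_n=0$, contrary to
$(\LL f)^*\ne0$. So both are nonzero, and they have opposite signs
because $S=0$. One of them has the required sign.
\end{proof}

For $s=(s_0,\dots,s_n)\in\{\pm1\}^{n+1}$, let $N_\ell(s)$ be the number
of sign changes in $s_0,\dots,s_\ell$. Say that $s$ {\em fits} the arc
$\gamma_t$ if $s_k=\sgn f_k(t)$ whenever $f_k(t)\ne0$. By Lemma
\ref{th:tri}(ii), this notion does not depend on the pencil.

\begin{lemma}\label{th:sturm}
Let $s$ fit $\gamma_0$ and let $s'$ fit $\gamma_1$.
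\begin{description}
\item[(i)] If $s_n=s_n'=\sgn f_n(t)$ for all $0<t<1$, then
$N_n(s')\le N_n(s)$.
\item[(ii)] If $\nu(f_n)\ge\nu(f_{n-1})$ at every $t_0\in[0,1]$, then
$N_{n-1}(s')\le N_{n-1}(s)$.
\end{description}
\end{lemma}

\begin{proof}
Put $\ell=n$ in case (i) and $\ell=n-1$ in case (ii). The vector
$(\sgn f_k(t))_k$ is locally constant outside a finite subset of
$[0,1]$. Let $s^-$ and $s^+$ be its values just to the left and right of
a point $t_0$. Let $s^0$ be any vector fitting $\gamma_{t_0}$, with
$s^0_n=s_n$ in case (i). It suffices to prove
\begin{equation}\label{eq:local}
N_\ell(s^-)\ge N_\ell(s^0)\ge N_\ell(s^+),
\end{equation}
where only one inequality is meant at an endpoint.

Call $k\le\ell$ an {\em anchor} if it is stable at $t_0$, or if $k=n$.
At an anchor, $s^-$, $s^0$ and $s^+$ agree.

Start from any $k\le\ell$ and apply Lemma \ref{th:neighbor} repeatedly,
on a fixed side of $t_0$. Since $\nu$ strictly decreases, no index is
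repeated, so we reach an anchor. In case (ii) the hypothesis forbids a
step from $n-1$ to $n$. The path therefore stays in $\{0,\dots,\ell\}$.

On the right of $t_0$ the sign is constant along the path. Hence every
maximal run of equal signs in $s^+_0,\dots,s^+_\ell$ contains an anchor.
This gives the second inequality in (\ref{eq:local}).

On the left of $t_0$ the sign alternates along the path. Multiply the
$k$th entries of $s^-$ and $s^0$ by $(-1)^k$, which replaces $N_\ell$ by
$\ell-N_\ell$. The same argument now gives the first inequality.
\end{proof}

\paragraph{Going around the origin.}
Write $Lf=hX$ as in (\ref{eq:factor}), and put $\Theta:=(-2i\zb)^nX$.
Then $\LL f=h\Theta$ and $\ind(\Theta)=\rind(Lf)-n$. We must show that
$\ind(\Theta)\le0$.

Off the origin, the analytic sets
\[
Z_c:=\{(\re\Theta)^2=c^2(\im\Theta)^2\},\qquad c>0,
\]
are pairwise disjoint. Fix $c$ so that $Z_c$ is a proper analytic germ
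sharing no half-branch with $\{h=0\}$. If $Z_c$ has no half-branches,
then $\Theta$ avoids a line and $\ind(\Theta)=0$. Otherwise the
half-branches of $Z_c$ cut a small punctured disk into finitely many
sectors. Call a sector {\em real} if $|\re\Theta|>c|\im\Theta|$ in it,
and {\em imaginary} if the opposite inequality holds. The half-branches
of $\{h=0\}$ cut the sectors into {\em subsectors}.

Each half-branch of $Z_c$ or $\{h=0\}$ has the form $\theta=\gamma(r)$,
with $\gamma$ a convergent Puiseux series. Let $q$ be a common
denominator of their exponents. The two sides of a subsector, taken
counterclockwise, span a pencil. For $0<t<1$ the germ of $\gamma_t$ lies
inside the subsector, so $(\LL f)^*\ne0$.

Write $\epsilon^{-1}\Theta^*=a-ib$ with real series $a,b$. Then
\begin{equation}\label{eq:top}
f_n=h^*a,\qquad f_{n-1}=v_0(h^*b).
\end{equation}
Since $\epsilon$ has constant term $1$, along each arc $\gamma_t$ we
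have
\begin{equation}\label{eq:approx}
a=\re\Theta+o(|\Theta|),\qquad b=-\im\Theta+o(|\Theta|)\qquad(r\to0).
\end{equation}

Choose once and for all a fitting vector for each half-branch of $Z_c$.
For a quantity attached to these half-branches, let $\Delta$ denote its
increment across a sector, taken counterclockwise.

\begin{lemma}\label{th:sectors}
$\Delta N_n\le0$ across a real sector, and $\Delta N_{n-1}\le0$ across
an imaginary sector.
\end{lemma}

\begin{proof}
Consider a subsector of a real sector. Both $h$ and $\re\Theta$ have
constant sign in it. By (\ref{eq:top}) and (\ref{eq:approx}), so does
$f_n(t)$ for $0<t<1$. It has the same nonzero sign on any side that
belongs to $Z_c$.

On a half-branch of $\{h=0\}$ we have $f_{n-1}=f_n=0$, so the last two
entries of a fitting vector are arbitrary. Let $\chi_-$ and $\chi_+$ be
the signs of $f_n$ in the preceding and following subsectors. Choose
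fitting vectors $s^{\rm in}$ and $s^{\rm out}$ that end in
$(-\chi_-,\chi_-)$ and $(\chi_+,\chi_+)$ respectively, and agree
elsewhere. The last two entries add at least one sign change to
$s^{\rm in}$ and at most one to $s^{\rm out}$. So
$N_n(s^{\rm out})\le N_n(s^{\rm in})$. Apply Lemma \ref{th:sturm}(i) to
the successive subsectors, using $s^{\rm in}$ on arrival at such a
half-branch and $s^{\rm out}$ on departure. This proves the first
assertion.

In a subsector of an imaginary sector, (\ref{eq:approx}) gives
$|a(t)|\le(c+1)|b(t)|$ for every $t$, in the ordering of series. Thus
the leading exponent of $a$ is at least that of $b$. If the exponents
are equal, the same inequality holds for the leading coefficients, as
functions of $t$. By (\ref{eq:top}), $\nu(f_n)\ge\nu(f_{n-1})$ at every
$t_0$. Choose one fitting vector for each half-branch of $\{h=0\}$, and
apply Lemma \ref{th:sturm}(ii) to the successive subsectors.
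\end{proof}

We can now finish the proof. On a half-branch of $Z_c$ put
$E:=N_n-N_{n-1}$. There $h\ne0$, and both components of $\Theta$ are
comparable with $|\Theta|$. By (\ref{eq:top}) and (\ref{eq:approx}),
\[
E=\begin{cases}
1&\text{if }\re\Theta\cdot\im\Theta>0,\\
0&\text{if }\re\Theta\cdot\im\Theta<0.
\end{cases}
\]

Follow $\Theta$ along a small circle. In an imaginary sector it does not
meet the real axis. In a real sector it stays in the right half plane or
in the left one, so its net number of crossings of the real axis is
$\Delta E$. Hence
\[
2\,\ind(\Theta)=\sum_{\text{real}}\Delta E .
\]
The increments of $N_{n-1}$ over all sectors add up to zero. Lemma
\ref{th:sectors} therefore gives
\[
2\,\ind(\Theta)=\sum_{\text{real}}\Delta N_n
+\sum_{\text{imaginary}}\Delta N_{n-1}\le0 ,
\]
and Theorem \ref{th:main} follows. \qed

\end{document}
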